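\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=red,urlcolor=red]{hyperref}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\pf{{\mathfrak p}}
\def\ssm{\smallsetminus}
\def\g{\gamma}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{Tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Non-algebraic Hodge classes on Klein hypersurfaces]{Integrality of periods and non-algebraic Hodge classes on Klein hypersurfaces}
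\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the integral Hodge conjecture fails in the middle cohomology of the Klein sextic fourfold, the Klein quartic sixfold and the Klein cubic tenfold. These are smooth hypersurfaces over $\QQ$ whose Hodge structure has complex multiplication. It also fails for Klein hypersurfaces in every even dimension $\ge 4$, and for closely related hypersurfaces in every degree $\ge 3$, where the defect grows exponentially with the dimension. The obstruction is that an algebraic cycle has an integral class in twisted de Rham cohomology. This imposes a divisibility condition on products of values of the Gamma function, which can be violated at a prime of bad reduction.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X\subset\PP^{n+1}$ be a smooth complex hypersurface of degree $d$ and even dimension $n$. The integral Hodge conjecture for $H^n(X;\ZZ)$ asserts that every class of type $(n/2,n/2)$ is \emph{algebraic}, that is, an integral combination of classes of subvarieties. This is true for surfaces and for cubic fourfolds \cite{voisin}, and it has been verified for several Fermat hypersurfaces \cite{ds,amv}. We show that it is false for the Klein hypersurface
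\[
x_1^{d-1}x_2+x_2^{d-1}x_3+\cdots+x_{n+2}^{d-1}x_1=0
\]
when $(d,n)$ is $(6,4)$, $(4,6)$ or $(3,10)$ (Corollary \ref{cor:three}). The first of these is a Calabi--Yau fourfold and the last is a cubic.

Our main theorem \ref{thm:main} concerns a family of hypersurfaces that contains those of Fermat and Klein. It produces primitive integral Hodge classes which can only be algebraic if an explicit quotient by Gamma values is an algebraic integer. Besides the three examples above, it gives Klein counterexamples in every even dimension $n\ge4$ (Corollary \ref{cor:dim}). It also gives counterexamples in every degree $d\ge3$ and every sufficiently large even dimension, with a class that has no algebraic multiple below a bound exponential in $n$ (Corollary \ref{cor:degree}).

To our knowledge no smooth hypersurface was known to carry a non-algebraic integral Hodge class in its middle cohomology. The classes of Atiyah and Hirzebruch \cite{ah} are torsion. Koll\'ar's classes \cite{kollar} do live on hypersurfaces, and Totaro \cite{totaro} found such examples over number fields by reduction modulo $p$, following Hassett and Tschinkel. These classes are rational multiples of a power of the hyperplane class and lie outside the middle degree. The more recent examples in \cite{bo,shen,egfs} involve a very general variety and are found by letting it degenerate. A Klein hypersurface, in contrast, is one explicit variety with complex multiplication. The rational Hodge conjecture has recently been proved for Klein fourfolds \cite{pv} and for all abelian varieties with complex multiplication \cite{openai}. Our examples show that it has no integral counterpart for varieties of CM type, even if their cohomology is torsion free.

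The starting point was Looijenga's paper \cite{looijenga}. It compares the integral homology of a hypersurface with that of its cyclic cover by way of the Milnor fiber, and shows that lattices with quite different Hodge structures can agree modulo the order of the covering group. Our classes owe their existence to a congruence of this kind (Remark \ref{rem:congruence}). In Section \ref{sect:milnor} we use the Milnor fiber to turn a cohomology class into a linear form on contours of integration. In Section \ref{sect:cycle} we prove that for an algebraic class this linear form is given by integrating $Pe^{-F}$, where $F$ is the equation of $X$ and $P$ is a polynomial with \emph{integral} coefficients. Over $\CC$, polynomials representing algebraic classes are familiar from the Kapustin--Li formula and from the study of periods \cite{povain,villaflor,fk}, and the appearance of Gamma values is classical \cite{deligne}. The integrality rests on the relative fundamental class of Ang\'eniol and El Zein \cite{aez}. What is new is the observation that integral Hodge classes need not share it.

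We do not decide the integral Hodge conjecture for Fermat hypersurfaces or for abelian varieties with complex multiplication.

\section{The Milnor fiber with integral coefficients}\label{sect:milnor}

Throughout, $N=2c\ge4$ and $n=N-2$, and $F\in\CC[x_1,\dots,x_N]$ is homogeneous of degree $d$ and defines a smooth hypersurface $X\subset\PP^{N-1}$. (Co)homology has integral coefficients unless we say otherwise. We write $\ii=\sqrt{-1}$ and $\dd x=\dd x_1\wedge\cdots\wedge\dd x_N$.

Let $V=F^{-1}(0)\subset\CC^N$. The map $F:\CC^N\ssm V\to\CC^\times$ is a fiber bundle whose monodromy is scalar multiplication by $e^{2\pi\ii/d}$. Its fiber is the Milnor fiber, a wedge of $(N-1)$-spheres \cite{milnor}. It is the part of the $\mu_d$-cover of $\PP^{N-1}$ ramified along $X$ that lies over the complement of $X$. For $R>0$ the open set $U_R=\{\re F>R\}$ has the homotopy type of this fiber. Hence
\[
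\Lambda:=H_N(\CC^N,U_R)
\]
is a free abelian group that does not depend on $R$, and its dual is $\Lambda^\vee=H^N(\CC^N,U_R)$. Linear transformations preserving $F$ act on both groups, and we let them act so that the pairing $\la\;,\;\ra$ is invariant.

Pull-back along the $\CC^\times$-bundle $V\ssm\{0\}\to X$ and duality give a map
\begin{multline*}
\phi:H^n(X)\to H^n(V\ssm\{0\})\cong H^{BM}_N(V\ssm\{0\})\cong H^{BM}_N(V)\\
\cong H^N(\CC^N,\CC^N\ssm V)\to\Lambda^\vee ,
\end{multline*}
which is equivariant for these transformations. If $Z\subset X$ is a subvariety of dimension $c-1$ with affine cone $C$, then $\phi[Z]$ is the restriction of $[C]\in H^N(\CC^N,\CC^N\ssm C)$. The next lemma is a variant of Lemmas 1.1 and 3.1 of \cite{looijenga}.

\begin{lemma}\label{lemma:onto}
The image of $\phi$ is the group of $\mu_d$-invariants in $\Lambda^\vee$.
\end{lemma}
\begin{proof}
As $n$ is even we have $H^{n-1}(X)=0$, so the first arrow is onto by the Gysin sequence. The last arrow is the restriction $H^{N-1}(\CC^N\ssm V)\to H^{N-1}(U_R)$. By the Wang sequence its image consists of the monodromy invariants.
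\end{proof}

By a \emph{contour} we mean a continuous, piecewise smooth map $\g:\RR^N\to\CC^N$ which grows at most polynomially, as do its first derivatives, and for which $\re F(\g(s))-|s|$ is bounded from below. The restriction of $\g$ to a large cube defines an element of $\Lambda$, which we also denote by $\g$. For every polynomial $P$ the integral $\int_\g Pe^{-F}\dd x$ converges.

\section{A polynomial associated with an algebraic cycle}\label{sect:cycle}

Let $O$ be a discrete valuation ring of characteristic zero and put $S=O[x_1,\dots,x_N]$. Let $\Omega^j$ be the $S$-module of $j$-forms relative to $O$, graded by giving $x_i$ and $\dd x_i$ weight one. Let $\pf\subset S$ be a homogeneous prime ideal of height $c$ with $\pf\cap O=0$. Since $S$ is regular, the local cohomology modules $H^i_\pf(\Omega^j)$ vanish for $i<c$.

The following lemma says that the fundamental class has no denominators. More general statements can be found in \cite{aez} and \cite{cr}. We give a proof because everything depends on it.

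\begin{lemma}\label{lemma:class}
Write the variables as $y_1,\dots,y_c,z_1,\dots,z_c$ and suppose that $S/\pf$ is finite over $T=O[y_1,\dots,y_c]$. Then there are homogeneous elements $f_1,\dots,f_c\in\pf$ and $g\in S\ssm\pf$ with $\pf S[1/g]=(f_1,\dots,f_c)S[1/g]$, and there is a class $\kappa\in H^c_\pf(\Omega^c)$ which after inverting $g$ is represented by
\begin{equation}\label{eqn:symbol}
\frac{\dd f_1\wedge\cdots\wedge\dd f_c}{f_1\cdots f_c}.
\end{equation}
This class has weight zero. It satisfies $\dd\kappa=0$, and $f\kappa=0$ and $\dd f\wedge\kappa=0$ for all $f\in\pf$.
\end{lemma}
\begin{proof}
Let $L_0\subset L$ be the fraction fields of $T\subset S/\pf$, and let $f_j\in T[z_j]$ be the minimal polynomial of $z_j\in L$ over $L_0$. It is monic and homogeneous. The algebra $B=S/(f_1,\dots,f_c)$ is finite and free over $T$, and $B\otimes_TL_0$ is a product of fields, one of which is $L$. So the $f_j$ generate $\pf$ after inverting a suitable homogeneous $g\notin\pf$. Let $\eps\in B\otimes_TL_0$ be the idempotent belonging to $L$, and write $\dd f_1\wedge\cdots\wedge\dd f_c=\sum_I\nu_I\,\dd x_I$.

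We claim that $\eps\nu_I\in B$. By Euler's formula the dual of $B$ for the trace form is $\Delta^{-1}B$, where $\Delta=\prod_j\p f_j/\p z_j$. Moreover $\nu_I/\Delta$ is in $L$ equal to $\pm\p(x_J)/\p(y)$, the Jacobian determinant of the variables not in $I$ with respect to $y$. As $T$ is normal, it therefore suffices to prove the following. If $A$ is the local ring of $T$ at a prime of height one and $A'$ is its integral closure in $L$, then for $b_1,\dots,b_c\in A'$ the Jacobian $\p(b)/\p(y)$ lies in the inverse different of $A'$ over $A$.

Write $A'$ as a quotient of a polynomial ring $A[\tau_1,\dots,\tau_s]$ and lift the $b_i$ to this ring. Both rings are regular. So at a maximal ideal of $A'$ the kernel is generated by $s$ elements $q_1,\dots,q_s$, and there $\det(\p q/\p\tau)$ generates the different (\cite{kunz}, \S10). The chain rule gives
\[
\det\Big(\frac{\p q}{\p\tau}\Big)\cdot\frac{\p(b)}{\p(y)}=\pm\det\Big(\frac{\p(b,q)}{\p(y,\tau)}\Big)\in A',
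\]
where on the right $y$ and $\tau$ are treated as independent variables. This proves the claim.

Choose $\nu\in\Omega^c$ whose coefficients reduce to the $\eps\nu_I\in B$. The class $\kappa$ of $\nu/(f_1\cdots f_c)$ in $H^c_{(f_1,\dots,f_c)}(\Omega^c)$ is killed by $\pf$. As the $f_j$ form a regular sequence, the $\pf$-power torsion of this module is $H^c_\pf(\Omega^c)$. So $\kappa$ lies in $H^c_\pf(\Omega^c)$, and after inverting $g$ it is given by \eqref{eqn:symbol}. The modules $\Omega^j/(f_1^k,\dots,f_c^k)\Omega^j$ have no embedded primes, so $g$ is a nonzero divisor on $H^c_\pf(\Omega^j)$. The remaining assertions may therefore be checked on \eqref{eqn:symbol}, where they are clear.
\end{proof}

Let $\Qbar\subset\CC$ be the field of algebraic numbers. We fix a non-archimedean valuation $v$ of $\Qbar$ and denote its valuation ring by $O_v$. Notice that the next proposition assumes nothing about the reduction of $X$ at $v$.

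\begin{proposition}\label{prop:integral}
Suppose that $F$ has coefficients in $O_v$ and that $\alpha\in H^n(X)$ is algebraic. Then there is a polynomial $P\in O_v[x_1,\dots,x_N]$ of degree $\le cd-N$ such that for every contour $\g$,
\[
\la\phi(\alpha),\g\ra=\frac1{(2\pi\ii)^c}\int_\g Pe^{-F}\dd x .
\]
\end{proposition}
\begin{proof}
Every connected component of the Hilbert scheme of $X$ has a $\Qbar$-point. So we may assume that $\alpha=[Z]$, with $Z$ an irreducible subvariety defined over a number field $K$. Let $C$ be the cone over $Z$, put $O=O_v\cap K$, and let $\pf\subset S$ be the ideal of polynomials vanishing on $C$. The scheme $\operatorname{Proj}(S/\pf)$ is flat over $O$, so its closed fiber has dimension $c-1$. After enlarging $K$ and changing coordinates over $O$, the first $c$ coordinates have no common zero on that fiber. By Nakayama's lemma the hypothesis of Lemma \ref{lemma:class} is then fulfilled, and we obtain a class $\kappa$.

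Choose homogeneous generators of $\pf$, one of which is $F$. Let $(\check C^\bullet,\delta)$ be the associated \v Cech complex, which starts with $\check C^0=S$ and computes $H^\bullet_\pf$. On $\check C^\bullet\otimes_S\Omega^\bullet$ we have a second differential
\[
\nabla=\dd-\dd F\wedge ,
\]
which commutes with $\delta$ and raises weights by at most $d$. Represent $\kappa$ by a $\delta$-cocycle $u_c\in\check C^c\otimes\Omega^c$ of weight zero. Since $\dd\kappa=0$ and $\dd F\wedge\kappa=0$, we can write $\nabla u_c=\delta u_{c-1}$. Then $\nabla u_{c-1}$ is a $\delta$-cocycle, and it is a coboundary because $H^{c-1}_\pf$ vanishes. Continuing in this way we find $u_i\in\check C^i\otimes\Omega^{N-i}$ for $0\le i\le c$, of weight at most $(c-i)d$, with $\nabla u_i=\delta u_{i-1}$. In particular $u_0=P\,\dd x$ with $P\in S$ of degree $\le cd-N$.

We now pass to holomorphic forms. As $\dd(e^{-F}u)=e^{-F}\nabla u$, the $e^{-F}u_i$ make up, with suitable signs, a cocycle of degree $N$ in the \v Cech--de Rham complex of the pair $(\CC^N,\CC^N\ssm C)$. Its class is a multiple of $[C]$, because $C$ is irreducible, and the factor can be read off on a small ball around a general point of $C$. There $f_1,\dots,f_c$ belong to a coordinate system and $H^i_C(\Omega^j)=0$ for $i<c$. So a cocycle whose components are forms of degree $\ge c$ is determined, up to a coboundary, by the class in $H^c_C(\Omega^c)$ of its leading component. In our case that class is $e^{-F}\kappa$, which equals $\kappa$ since $F\kappa=0$. By \eqref{eqn:symbol} and Cauchy's formula the cocycle thus represents $\pm(2\pi\ii)^c[C]$.

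Let $\xi\in\Omega^{N-1}[1/F]$ be the component of $u_1$ that belongs to the generator $F$. The restriction of our cocycle to the pair $(\CC^N,U_R)$ is given by $e^{-F}P\,\dd x$ and its primitive $e^{-F}\xi$ on $U_R$. For a large cube $Q\subset\RR^N$ we therefore have
\[
\pm(2\pi\ii)^c\la\phi(\alpha),\g\ra=\int_{\g|Q}Pe^{-F}\dd x-\int_{\g|\p Q}e^{-F}\xi .
\]
The sign does not depend on $\g$ and can be absorbed in $P$. The last integral tends to zero as $Q$ exhausts $\RR^N$.
\end{proof}

\section{Hypersurfaces of Klein type}\label{sect:klein}

From now on $d\ge3$ and $r:=1-d$. To a permutation $\sigma$ of $\{1,\dots,N\}$ we attach the polynomial
\[
F_\sigma=m_1+\cdots+m_N,\qquad m_i:=x_i^{d-1}x_{\sigma^{-1}(i)},
\]
and the hypersurface $X_\sigma\subset\PP^{N-1}$ that it defines. The identity gives the Fermat hypersurface and an $N$-cycle gives the Klein hypersurface.

Modulo a prime dividing $d-1$, the partial derivatives of $F_\sigma$ generate the ideal $(x_1^{d-1},\dots,x_N^{d-1})$. Nakayama's lemma, applied in each degree, shows that the Jacobian ring of $F_\sigma$ over $\QQ$ is spanned by the monomials all of whose exponents are at most $d-2$. In particular $X_\sigma$ is smooth.

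Let $G\subset(\CC^\times)^N$ be the group defined by $m_1=\cdots=m_N=1$. It preserves $F_\sigma$ and contains the scalars $\mu_d$. If $E$ is the matrix whose rows are the exponents of the $m_i$, then
\begin{equation}\label{eqn:order}
|G|=|\det E|=\prod_l|r^{\,l}-1|,
\end{equation}
where $l$ runs through the lengths of the cycles of $\sigma$.

We call a vector $a=(a_1,\dots,a_N)$ of rational numbers with $0<a_i<1$ \emph{admissible} if $a_{\sigma(i)}\equiv ra_i\pmod\ZZ$ for all $i$. This means that $m_1^{a_1}\cdots m_N^{a_N}$ is a monomial $x^{k(a)}$. Its exponents
\[
k(a)_i=(d-1)a_i+a_{\sigma(i)}
\]
lie in $\{1,\dots,d-1\}$. The character $\chi_a:g\mapsto g^{k(a)}$ of $G$ has as its order the least common denominator $D$ of the $a_i$. For $t\in(\ZZ/D)^\times$ we let $ta$ denote the vector of fractional parts of the $ta_i$. It is admissible as well, and $\chi_{ta}=\chi_a^t$. We say that $a$ is \emph{balanced} if it is admissible and if for every $t$ the entries of $ta$ have mean $\frac12$, that is, have sum $c$. This is the usual condition for a Hodge character; the Klein case is studied in \cite{pv}. We put
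\[
\Gamma(a):=\frac{\Gamma(a_1)\cdots\Gamma(a_N)}{(2\pi)^c},
\]
and we write $\Phi_D$ for the $D$th cyclotomic polynomial and $\zeta_D=e^{2\pi\ii/D}$.

\begin{theorem}\label{thm:main}
Let $a$ be balanced, with least common denominator $D$. Then there is a primitive integral Hodge class $\alpha\in H^n(X_\sigma)$ with the following property. If $\ell\in\ZZ$ is such that $\ell\alpha$ is algebraic, then
\begin{equation}\label{eqn:main}
\frac{\ell\,|G|}{\Phi_D'(\zeta_D)\,\Gamma(ta)}
\end{equation}
is an algebraic integer for every $t\in(\ZZ/D)^\times$.
\end{theorem}

The proof is given in Section \ref{sect:proof}. To apply the theorem we fix a prime $p$ and a valuation $v$ of $\Qbar$ with $v(p)=1$. The number $\Phi_D'(\zeta_D)$ generates the different of $\QQ(\zeta_D)$, so if $p$ divides $D$ exactly once, then
\begin{equation}\label{eqn:different}
v\big(\Phi_D'(\zeta_D)\big)=1-\tfrac1{p-1}.
\end{equation}
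For $0<y<1$ we have Gauss's multiplication formula and its additive companion:
\begin{equation}\label{eqn:gauss}
\prod_{j=0}^{p-1}\Gamma\Big(\frac{y+j}p\Big)=(2\pi)^{\frac{p-1}2}p^{\frac12-y}\,\Gamma(y),\qquad
\sum_{j=0}^{p-1}\frac{y+j}p=\frac{p-1}2+y .
\end{equation}
The power of $p$ in the first formula is the source of all our examples.

\begin{corollary}\label{cor:three}
Let $(d,n,p)$ be one of
\[
(6,4,7),\qquad(4,6,5),\qquad(3,10,7),\qquad(3,10,13).
\]
Then the Klein hypersurface of degree $d$ and dimension $n$ has a primitive integral Hodge class $\alpha$ in degree $n$ such that $\ell\alpha$ is not algebraic for any $\ell$ prime to $p$. In particular, it does not satisfy the integral Hodge conjecture.
\end{corollary}
\begin{proof}
In each case $p\equiv1\pmod d$, the number $p-1$ divides $N$, and
\[
N\big(\tfrac12-\tfrac1d\big)=2 .
\]
By \eqref{eqn:order} the order of $G$ is one of
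\[
5^6-1=2^3\cdot3^2\cdot7\cdot31,\quad 3^8-1=2^5\cdot5\cdot41,\quad 2^{12}-1=3^2\cdot5\cdot7\cdot13,
\]
and so $v(|G|)=1$. Put $D=pd$ and let $H\subset(\ZZ/D)^\times$ be the subgroup of residues that are $1$ modulo $d$. It has order $p-1$ and contains $r$. Take $\sigma(i)=i+1$, with indices modulo $N$, and let $a_i$ be the fractional part of $r^i/D$. Since $r^N\equiv1\pmod D$, this vector is admissible.

Let $t\in(\ZZ/D)^\times$ and let $y$ be the fractional part of $t/d$. As $u$ runs through the coset $tH$, the fractional part of $u/D$ runs through the numbers $(y+j)/p$ with $0\le j<p$, except for the one that equals $y$. By \eqref{eqn:gauss} these numbers have mean $\frac12$. In the last three cases $r$ is a primitive root modulo $p$ and so generates $H$. Hence $a$ is balanced. In the first case $r$ generates $\{1,25,37\}\subset(\ZZ/42)^\times$, whose cosets are
\[
\{1,25,37\},\quad\{13,19,31\},\quad\{5,17,41\},\quad\{11,23,29\}.
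\]
Each has mean $21$, so here too $a$ is balanced.

The same description of $H$, with $y=1/d$, combined with \eqref{eqn:gauss} gives
\[
\prod_{t\in H}\Gamma(ta)=p^{N(\frac12-\frac1d)}=p^2 .
\]
Suppose that $\ell\alpha$ is algebraic, where $\alpha$ is the class of Theorem \ref{thm:main}. By \eqref{eqn:different} the product of the algebraic integers \eqref{eqn:main} over $t\in H$ has valuation
\[
(p-1)\big(v(\ell)+\tfrac1{p-1}\big)-2=(p-1)v(\ell)-1 .
\]
This must be nonnegative, and so $p$ divides $\ell$.
\end{proof}

The same computation applies to $(d,n,p)=(4,2,5)$ and $(3,4,7)$. There $N(\frac12-\frac1d)=1$ and the valuation comes out as $(p-1)v(\ell)$. So for the Klein quartic surface and the Klein cubic fourfold, where the integral Hodge conjecture is known to hold, the condition of Theorem \ref{thm:main} is met with nothing to spare.

\begin{corollary}\label{cor:dim}
For every even $n\ge4$, the integral Hodge conjecture fails in the middle cohomology of the $n$-dimensional Klein hypersurface of degree $d$ for all $d$ in some infinite arithmetic progression.
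\end{corollary}
\begin{proof}
For $n=4$ and $n=6$, the vector $a$ of the previous proof stays balanced, and $v(|G|)$ stays equal to $1$, if we change the degree by a multiple of $pD$. This gives the degrees $d\equiv6\pmod{294}$ and $d\equiv4\pmod{100}$.

For $n\ge8$ we take $p=2$. Put $q=2^N-1$ and let $d\equiv q-1\pmod{8q}$, so that $r\equiv2\pmod q$ and $r\equiv3\pmod8$. Let $u_i$ and $a_i$ be the fractional parts of $2^i/q$ and $\frac12+2^i/q$, for $i\in\ZZ/N$. Then $a$ is admissible for $\sigma(i)=i+1$, and $D=2q$. The numbers $u_i$ and $a_i$ are, in some order, $\frac12u_{i+1}$ and $\frac12(u_{i+1}+1)$. So \eqref{eqn:gauss} gives
\[
a_i+u_i=\tfrac12+u_{i+1},\qquad
\Gamma(a_i)\Gamma(u_i)=(2\pi)^{\frac12}\,2^{\frac12-u_{i+1}}\,\Gamma(u_{i+1}).
\]
The first identity also holds for $ta$ and $tu$, and summing it over $i$ shows that $a$ is balanced. Since $\sum u_i=1$, the second gives $\Gamma(a)=2^{c-1}$.

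From $r\equiv3\pmod8$ we get $v(|G|)=v(r^N-1)=2+v(N)$. If $\ell\alpha$ is algebraic, then Theorem \ref{thm:main} yields $v(\ell)\ge c-3-v(N)$. This is positive for every even $N\ge10$.
\end{proof}

\begin{corollary}\label{cor:degree}
Fix $d\ge3$ and a prime $p$ that does not divide $d(d-1)$. For every sufficiently large even $n$ there are a permutation $\sigma$ and a primitive integral Hodge class $\alpha\in H^n(X_\sigma)$ such that $\ell\alpha$ can only be algebraic if $p^e$ divides $\ell$, where
\[
e\ge\frac{d-2}{2d(p+1)}\,n-O(\log n).
\]
\end{corollary}
\begin{proof}
As $p$ is odd, we can write $N=(p+1)L+2s$ with $0\le2s<p$. Put $y=1/d$. Let $a$ consist of $L$ copies of each of the numbers $(y+j)/p$ with $0\le j<p$, together with $s$ copies of $y$ and $L+s$ copies of $1-y$.

Modulo $\ZZ$, multiplication by $r$ fixes $y$ and $1-y$ and permutes the numbers $(y+j)/p$. For each orbit on the latter, of length $l$ say, we arrange the corresponding $lL$ entries of $a$ in a single cycle of $\sigma$ along which they get multiplied by $r$. We let $\sigma$ fix the remaining indices. Then $a$ is admissible. By \eqref{eqn:gauss} and the reflection formula it is balanced, and
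\[
\Gamma(a)=p^{L(\frac12-\frac1d)}\,(2\sin\pi y)^{-L-s}.
\]
The last factor is a unit at $p$, because $p$ does not divide $d$.

Up to a power of $d$, the order of $G$ is a product of at most $p$ factors $|r^{\,lL}-1|$, with $l\le p$. Each of these satisfies
\[
v(r^{\,lL}-1)\le v(r^{(p-1)lL}-1)=v(r^{\,p-1}-1)+v(lL).
\]
So $v(|G|)=O(\log L)$, and Theorem \ref{thm:main} gives $v(\ell)\ge L(\frac12-\frac1d)-O(\log L)$.
\end{proof}

\begin{example}[Cyclic covers]
A fixed point of $\sigma$ exhibits $X_\sigma$ as a $\mu_d$-cover of $\PP^n$ ramified along a smooth hypersurface. In the last proof take $d=9$, $p=5$, $L=1$ and $s=0$. We obtain the fourfold
\[
x_1^8x_2+x_2^8x_3+x_3^8x_4+x_4^8x_1+x_5^9+x_6^9=0,
\]
with $|G|=81\cdot4095$ and $D=45$. The valuation of \eqref{eqn:main} for $\ell=t=1$ is $\frac14-\frac7{18}<0$. So this cyclic cover of $\PP^4$ is a counterexample.

We can also add two $d$th powers of new variables to an equation of Corollary \ref{cor:three}, and append the entries $1/d$ and $1-1/d$ to $a$. This changes $|G|$ and $\Gamma(ta)$ by units at $p$, and it can be repeated. So there are counterexamples among the sextics of every even dimension $\ge4$, the quartics of every even dimension $\ge6$ and the cubics of every even dimension $\ge10$.
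\end{example}

\begin{remark}\label{rem:congruence}
Here is one way to view Corollary \ref{cor:three}. The three hypersurfaces have the Hodge level of a Calabi--Yau fourfold: the extreme Hodge summand $H^{c+1,c-3}$ is a line. The group $G$ acts on it through $\chi_b$, where $b=(1/d,\dots,1/d)$, and $\chi_a/\chi_b$ has order $p$. The two characters therefore agree modulo $1-\zeta_p$. So we have Hodge classes that are congruent to classes two steps away from the middle of the Hodge decomposition. For the quartic surface and the cubic fourfold the distance is one step, which algebraic cycles can still bridge.
\end{remark}

\begin{remark}\label{rem:consequences}
The classes of Theorem \ref{thm:main} do have nonzero algebraic multiples. Shioda's monomial covering \cite{shioda} relates them to Hodge classes on a Fermat hypersurface (see \cite{pv}, \S2), and there \cite{openai} applies. For the sextic fourfold and the quartic sixfold this is also contained in Corollary 0.5 of \cite{pv}. None of our proofs depends on it.

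It follows that the Klein sextic fourfold $X$ has a non-algebraic integral Hodge class whose multiple by $7$ is algebraic. So the cycle map $CH^2(X)/7\to H^4(X;\ZZ/7)$ is not injective. Moreover, the unramified cohomology group $H^3_{nr}(X,\ZZ/7)$ is nonzero, since by \cite{ctv} it surjects onto the $7$-torsion of the group of integral Hodge classes of degree four modulo algebraic classes.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}\label{sect:proof}

We write $F$ and $X$ for $F_\sigma$ and $X_\sigma$. For $k\in\ZZ^N$ we put $|k|=\sum k_i$. The characters $g\mapsto g^k$ and $g\mapsto g^{k'}$ of $G$ are equal precisely when $x^{k'}=x^km_1^{j_1}\cdots m_N^{j_N}$ for some $j\in\ZZ^N$. In that case
\begin{equation}\label{eqn:shift}
k_i'=k_i+(d-1)j_i+j_{\sigma(i)},\qquad |k'|=|k|+d\,|j| .
\end{equation}

\begin{lemma}\label{lemma:minimal}
Let $k$ and $k'$ be related by \eqref{eqn:shift}, and suppose that $1\le k_i\le d-1$ and $k_i'\ge1$ for all $i$. Then $|k'|\ge|k|$. If equality holds and $k=k(a)$ with $a$ admissible, then $\prod_i\Gamma(a_i+j_i)$ is an integral multiple of $\prod_i\Gamma(a_i)$.
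\end{lemma}
\begin{proof}
Let $I$ be the set of indices $i$ with $j_i<0$. For $i\in I$ the inequality $k'_i\ge1$ gives
\[
j_i+j_{\sigma(i)}\ge(d-1-k_i)+(d-2)(-j_i-1)\ge0 .
\]
In particular $\sigma(I)$ is disjoint from $I$. Summing over $I$ and adding the remaining entries of $j$, which are nonnegative, we find $|j|\ge0$.

Suppose that $|j|=0$. Then $j$ vanishes outside $I\cup\sigma(I)$, and as $d\ge3$ we have $j_i=-1$, $j_{\sigma(i)}=1$ and $k_i=d-1$ for all $i\in I$. If $k=k(a)$, the last equality says that $a_{\sigma(i)}=(d-1)(1-a_i)$. Hence
\[
\frac{\Gamma(a_i-1)\,\Gamma(a_{\sigma(i)}+1)}{\Gamma(a_i)\,\Gamma(a_{\sigma(i)})}=\frac{a_{\sigma(i)}}{a_i-1}=1-d ,
\]
and the quotient of the two products is $(1-d)^{|I|}$.
\end{proof}

\begin{lemma}\label{lemma:type}
If $a$ is balanced, then the sum of the eigenspaces of $G$ in $H^n(X;\CC)$ for the characters $\chi_a^t$, with $t\in(\ZZ/D)^\times$, is primitive and of type $(c-1,c-1)$.
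\end{lemma}
\begin{proof}
These characters are nontrivial, so their eigenspaces are primitive. By Griffiths \cite{griffiths}, residues identify the primitive part of $H^{N-1-q,\,q-1}(X)$ equivariantly with the part of degree $qd-N$ of the Jacobian ring, tensored with $\dd x$. We saw in Section \ref{sect:klein} that this is spanned by the forms $x^{k'}\dd x/(x_1\cdots x_N)$ with $1\le k'_i\le d-1$ and $|k'|=qd$. Suppose that such a form has the character $\chi_{ta}$. Applying Lemma \ref{lemma:minimal} in both directions we get $|k'|=|k(ta)|=cd$, and so $q=c$.
\end{proof}

We next construct elements of $\Lambda$ and $\Lambda^\vee$. They are products of Hankel contours and play the role that Pham's cycles \cite{pham} have for the Fermat hypersurface. The map
\[
\varpi:\CC^N\to(\CC^\times)^N,\qquad\varpi(w)=\exp(E^{-1}w),
\]
is a universal covering with $m_i\circ\varpi=e^{w_i}$. For $\nu\in\ZZ^N$, translation by $2\pi\ii\nu$ covers the action of $g_\nu:=\varpi(2\pi\ii\nu)\in G$. Every element of $G$ arises in this way, and $\chi_a(g_\nu)=e^{2\pi\ii\,a\cdot\nu}$.

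Define a path $h:\RR\to\CC$ by
\[
h(s)=\begin{cases}\log|s|& s\le-1,\\ \pi\ii(s+1)&|s|\le1,\\ \log s+2\pi\ii& s\ge1,\end{cases}
\]
and let $h'=h+1-\pi\ii$ be its translate. Put
\[
\g(s)=\varpi\big(h(s_1),\dots,h(s_N)\big),\qquad
\g'(s)=\varpi\big(h'(s_1),\dots,h'(s_N)\big).
\]
Then $\g$ is a contour with $\re F\circ\g\ge-N$. We have $F\circ\g'=-e\cdot F\circ\g$, so $\g'$ is a proper map to $\CC^N$ that avoids $U_{3N}$. Intersection with it defines an element of $\Lambda^\vee$, which we also denote by $\g'$. For admissible $a$ we put
\[
\g_a:=\sum_{g\in G}\chi_a(g)^{-1}g\g\in\Lambda\otimes\CC,\qquad
\omega(a):=\prod_{i=1}^N\big(1-e^{2\pi\ii a_i}\big)\ne0 .
\]
Note that $g\g_a=\chi_a(g)\g_a$.

\begin{lemma}\label{lemma:periods}
Let $a$ be balanced.
\begin{enumerate}
\item[(i)] We have $\la\g',\g_a\ra=\pm\,\omega(a)$.
\item[(ii)] If $\beta\in H^n(X)$ is algebraic, then $\la\phi(\beta),\g_a\ra/\big(\omega(a)\Gamma(a)\big)$ is an algebraic integer.
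\end{enumerate}
\end{lemma}
\begin{proof}
(i) The cycles $\g'$ and $g\g$ lie in the torus, so their intersections can be counted on the universal cover. The path $h'$ meets $h+2\pi\ii\nu$ only for $\nu=0$ and $\nu=-1$. In both cases it does so once, transversally, at the point $1$, and the two intersections have opposite signs. Therefore
\[
\la\g',\g_a\ra=\pm\prod_{i=1}^N\sum_{\nu\in\ZZ}e^{-2\pi\ii a_i\nu}\;h'\cdot(h+2\pi\ii\nu)=\pm\,\omega(a).
\]

(ii) Hankel's formula states that for $b\notin\ZZ$,
\[
\int_he^{bw-e^w}\dd w=(e^{2\pi\ii b}-1)\,\Gamma(b).
\]
Consider a monomial form $\eta=x^{k'}\dd x/(x_1\cdots x_N)$ with all $k_i'\ge1$. The integral of $e^{-F}\eta$ over $\g_a$ vanishes unless $k'$ defines the character $\chi_a$. If it does, then $k'$ is related to $k=k(a)$ by \eqref{eqn:shift}, and
\[
\varpi^*\eta=(\det E)^{-1}\,e^{(a+j)\cdot w}\,\dd w_1\wedge\cdots\wedge\dd w_N .
\]
Since $|G|=|\det E|$, we get
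\[
\int_{\g_a}e^{-F}\eta=\pm\,\omega(a)\prod_{i=1}^N\Gamma(a_i+j_i).
\]
Now assume in addition that $|k'|\le cd=|k(a)|$. Then Lemma \ref{lemma:minimal} shows that this integral is an integral multiple of $(2\pi)^c\,\omega(a)\Gamma(a)$.

Let $v$ be any non-archimedean valuation of $\Qbar$, and let $P$ be the polynomial that Proposition \ref{prop:integral} attaches to $\beta$. Then $P\,\dd x$ is an $O_v$-linear combination of forms $\eta$ with $|k'|\le cd$. Hence the quotient in (ii) lies in $O_v$. As $v$ was arbitrary, it is an algebraic integer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $t\in(\ZZ/D)^\times$ put $\theta_t=1/\Phi_D'(\zeta_D^t)$. Each $\theta_t$ generates the inverse different of $\QQ(\zeta_D)$, so they differ by units. For $g\in G$ the number
\[
\rho_g:=\tr_{\QQ(\zeta_D)/\QQ}\big(\theta_1\chi_a(g)\big)=\sum_t\theta_t\,\chi_a(g)^t
\]
is then an integer. It depends only on the class of $g$ modulo $\mu_d$, because $|k(a)|=cd$ implies that $\chi_a$ is trivial on $\mu_d$.

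By Lemma \ref{lemma:onto} there is a class $\alpha_0\in H^n(X)$ with $\phi(\alpha_0)=\sum_{\zeta\in\mu_d}\zeta\g'$. We define
\[
\alpha:=\sum_{g\in G/\mu_d}\rho_g\,g\alpha_0\in H^n(X).
\]
This integral class lies in the sum of the eigenspaces for the characters $\chi_a^t$. By Lemma \ref{lemma:type} it is a primitive Hodge class.

We have $\phi(\alpha)=\sum_{g\in G}\rho_g\,g\g'$. The orthogonality of characters and Lemma \ref{lemma:periods}(i) give
\[
\la\phi(\alpha),\g_{ta}\ra=\sum_{g\in G}\rho_g\,\chi_a(g)^{-t}\,\la\g',\g_{ta}\ra=\pm\,|G|\,\theta_t\,\omega(ta).
\]
If $\ell\alpha$ is algebraic, we apply Lemma \ref{lemma:periods}(ii) to $\beta=\ell\alpha$ and the balanced vector $ta$. It tells us that $\ell\,|G|\,\theta_t/\Gamma(ta)$ is an algebraic integer. Up to a unit this is the number \eqref{eqn:main}.
\end{proof}

\end{document}
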